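\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] #1 \end{enumerate}}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\sT}{\mathsf T}
\newcommand{\sH}{\mathsf H}
\newcommand{\sW}{\mathsf W}
\newcommand{\tW}{\widetilde W}
\newcommand{\af}{\mathrm{af}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\KZ}{\mathrm{KZ}}
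\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Hecke algebras for Langlands parameters at roots of unity]
{Affine Hecke algebras for Langlands parameters\\ at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20C08, 22E50}
\maketitle

\begin{abstract}
Aubert, Moussaoui and Solleveld attached a twisted affine Hecke algebra to every
Bernstein component of enhanced Langlands parameters. They showed that the
component parametrizes the irreducible modules whenever the variables of the
algebra are specialized to positive numbers. We treat all complex
specializations.

The irreducible modules are always in canonical bijection with a subset of the
Bernstein component, and the decomposition matrix of the standard modules is
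unitriangular. The subset is the whole component if and only if the finite
parabolic subalgebras are semisimple. This excludes an explicit finite set of
roots of unity for each variable, and at the excluded values no bijection
compatible with central characters exists. The criterion holds for arbitrary
unequal parameters and extends, over $\C$, a theorem of Xi.
\end{abstract}

\tableofcontents

\section*{Introduction}

Fix a connected reductive group $\cG$ over a non-archimedean local field $F$, and
a Bernstein component $\Phi=\Phi_{\mathrm e}(\cG(F))^{\fs^\vee}$ of enhanced
L-parameters for $\cG(F)$. In \cite{AMS} Aubert, Moussaoui and Solleveld
constructed a twisted affine Hecke algebra $\cH(\fs^\vee,\vec{\mb z})$, which
depends on invertible variables $\mb z_1,\ldots,\mb z_d$. Let $\cH_{\vec z}$ be
its specialization at $\vec z\in(\C^\times)^d$. For $\vec z\in\R_{>0}^d$ their
main theorem attaches to each $p=(\phi,\rho)\in\Phi$ a standard module
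$\bar E(p,\vec z)$ with an irreducible quotient $\bar M(p,\vec z)$, such that
\begin{equation}\label{eq:AMS}
\Phi\longrightarrow\Irr(\cH_{\vec z}),\qquad p\mapsto\bar M(p,\vec z)
\end{equation}
is a bijection.

Both sides of \eqref{eq:AMS} make sense for every $\vec z$, so one may ask how
far the theorem extends. The difficult values are the roots of unity. They are
the complex model for representations of $\cG(F)$ in characteristic $\ell$, where
the cardinality of the residue field has finite multiplicative order. For
algebras with equal parameters $q$ the answer is a theorem of Xi \cite{Xi}: the
Kazhdan--Lusztig parametrization survives precisely when $q$ is not a zero of the
Poincar\'e polynomial of the finite Weyl group. But the algebras $\cH_{\vec z}$
usually have unequal parameters, and they involve an $R$-group with a 2-cocycle.

In this paper we answer the question for all Bernstein components. Each variable
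$\mb z_j$ belongs to a root system $R_j$, and hence to an affine Coxeter group.
Let $B_j\subset\C^\times$ be the set of values of $\mb z_j$ at which the Hecke
algebra of some finite parabolic subgroup of that group is not semisimple. It is
a finite set of roots of unity, which can be read off from Schur elements. We
order $\Phi$ by the size of the cocharacter coming from $\phi|_{\mathrm{SL}_2(\C)}$,
see \eqref{eq:order}, and we denote this strict partial order by $\prec$.

\begin{thmintro}\label{thm:A}
{\rm [see Proposition \ref{prop:Laurent} and Theorem \ref{thm:main}]}
Let $\vec z\in(\C^\times)^d$.
\enuma{
\item The character of the standard module attached to $p\in\Phi$ is a Laurent
polynomial in the variables $\mb z_j$. Its value at $\vec z$ is the character of
an $\cH_{\vec z}$-module $\bar E(p,\vec z)$.
\item There are a unique subset $\Phi_{\vec z}\subset\Phi$ and a unique bijection
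\[
\Phi_{\vec z}\longrightarrow\Irr(\cH_{\vec z}),\qquad p\mapsto\bar M(p,\vec z)
\]
such that in the Grothendieck group, for all $p\in\Phi$,
\begin{equation}\label{eq:tri}
[\bar E(p,\vec z)]\in[\bar M(p,\vec z)]+
\sum\nolimits_{p'\in\Phi_{\vec z},\,p'\succ p}\Z_{\geq0}\,[\bar M(p',\vec z)].
\end{equation}
Here $\bar M(p,\vec z)=0$ for $p\notin\Phi_{\vec z}$. For positive $\vec z$ this
bijection is \eqref{eq:AMS}.
\item $\Phi_{\vec z}=\Phi$ if and only if $z_j\notin B_j$ for all $j$. Otherwise
some central character carries strictly fewer irreducible modules than enhanced
L-parameters.
\item The subset and the bijection are equivariant for the unramified characters
of $\cG(F)$.
\item Suppose that $|z_j|>1$ for all $j$. Then bounded parameters correspond to
tempered modules. If $\Phi$ contains discrete parameters, then they correspond to
the essentially discrete series modules.
}
\end{thmintro}

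Thus the range $\R_{>0}^d$ in \eqref{eq:AMS} can be replaced by
$\prod_j(\C^\times\setminus B_j)$, and by no larger set.

The proof passes through a degenerate double affine Hecke algebra $\bH$, whose
parameters are logarithms $r_j$ of the $z_j$. In Section \ref{sec:DAHA} we prove
a Langlands classification for $\bH$, with the fundamental alcove in the role of
the dominant chamber. In Section \ref{sec:AHA} we realize the localizations of
the affine Hecke algebra as corners in those of $\bH$. This gives a
Knizhnik--Zamolodchikov functor, and we determine when it kills an irreducible
module. These two sections apply to arbitrary unequal parameters.

\begin{thmintro}\label{thm:B}
{\rm [see Theorem \ref{thm:general}]}
Consider a twisted affine Hecke algebra with arbitrary nonzero complex
parameters, and choose logarithms of the parameters.
\enuma{
\item Its irreducible modules are parametrized by a subset of the set of classes
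of tempered pairs (Definition \ref{def:temp}), with a unitriangular decomposition
matrix.
\item Every tempered pair occurs if and only if the algebra has finite global
dimension, if and only if all its finite parabolic subalgebras are semisimple.
}
\end{thmintro}

In Section \ref{sec:L} we choose the logarithms with $\im r_j>0$. Then the
tempered pairs are exactly the enhanced L-parameters, by the results of
\cite{AMS} on graded Hecke algebras. Analytic continuation in $\vec r$ identifies
the standard modules, and shows that the choice of logarithms does not matter.
Section \ref{sec:ex} lists the sets $B_j$ in some examples.\\

We now indicate what was known before, and which ideas we borrow. For equal
parameters that are not roots of unity the classification is due to Kazhdan and
Lusztig \cite{KaLu}. Xi's extension, which also covers positive characteristic,
uses the asymptotic Hecke algebra. For unequal parameters that tool rests on
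Lusztig's conjectures P1--P15, which are known only in special cases, see
\cite{DSPa}. Geometric classifications with unequal parameters, under
restrictions on their values, were found by Kato \cite{Kat} in type $C$ and by
Antor \cite{Ant} in type $G_2$. At roots of unity there are the announcement
\cite{Gro} and results for classical types, such as \cite{Ari2,VaVa2}. The
cocenter for arbitrary parameters is studied in \cite{CiHe}. Recently He
\cite{He} related the kernel of the trace map to finite dimensional subalgebras
of parahoric type, in any characteristic.

The closest work is that of Liu. Building on \cite{Vas,LuYu}, he classified in
\cite{Liu1} the simple modules of the degenerate double affine Hecke algebras
that come from cuspidal local systems on simple Lie algebras, by perverse sheaves
on cyclically graded Lie algebras. In \cite{Liu2} he realized the
Knizhnik--Zamolodchikov functor of \cite{VaVa1} by an idempotent. Together these
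yield a sheaf-theoretic parametrization at roots of unity for the corresponding
untwisted algebras, see also \cite{Liu3}. Our Proposition \ref{prop:KZ} is a
version of his construction for twisted algebras, proven with the residue
conditions of \cite{GKV}. Theorem \ref{thm:Langlands} is modelled on \cite{Eve},
and in type $A$ a classification by induced modules was given by Suzuki
\cite{Suz}. For finite Hecke algebras, triangular decomposition matrices were
obtained from Cherednik algebras in \cite{CGG}. Proposition \ref{prop:Laurent} is
related to the rationality of generic discrete series characters \cite{CiOp}.
To our knowledge, the sharp criterion for general unequal parameters is new, as
is the extension of \eqref{eq:AMS} to complex $\vec z$ for all Bernstein
components.

When some $z_j\in B_j$, the subset $\Phi_{\vec z}$ is determined by the characters
of the standard modules, but we do not describe it in closed form. We also do not
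treat coefficient fields of positive characteristic.

\numberwithin{equation}{section}

\section{Degenerate double affine Hecke algebras}\label{sec:DAHA}

\subsection{Definitions}\label{par:def}\

Let $(X,R,Y,R^\vee)$ be a reduced root datum with positive roots $R^+$ and Weyl
group $W^\circ$. We put
\[
T=\Hom(X,\C^\times),\quad n=\dim T,\quad \ft_\R=Y\otimes_\Z\R,\quad
\ft=\ft_\R\oplus i\ft_\R,\quad T_\un=\exp(i\ft_\R),
\]
and we write $\theta_x\in\cO(T)$ for the character $x\in X$. Let
$\lambda,\lambda^*\colon R\to\Z_{\geq0}^d$ be $W^\circ$-invariant functions with
$\lambda(\alpha)\neq0$, and with $\lambda^*(\alpha)=\lambda(\alpha)$ unless
$\alpha^\vee\in2Y$. In multi-index notation, put
\[
c_\alpha=\frac{(\vec{\mb z}^{\,\lambda(\alpha)+\lambda^*(\alpha)}\theta_\alpha-1)
(\vec{\mb z}^{\,\lambda(\alpha)-\lambda^*(\alpha)}\theta_\alpha+1)}{\theta_\alpha^2-1}.
\]
Let $W=W^\circ\rtimes\mf R$ be a finite group acting on the variety $T$, not
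necessarily faithfully, and extending the action of $W^\circ$. We assume that each
$\gamma\in\mf R$ acts as an automorphism of the based root datum followed by a
translation from $T_\un$, and that $\gamma(c_\alpha)=c_{\gamma\alpha}$. Let
$\natural$ be a normalized 2-cocycle of $W/W^\circ$. We inflate it whenever
needed, and denote the standard basis of a twisted group algebra by $\{\tau_w\}$.

The twisted affine Hecke algebra $\cH$ is the subalgebra of
$\C(T\times(\C^\times)^d)\rtimes\C[W,\natural]$ generated by
$\cO(T\times(\C^\times)^d)$, the $\tau_\gamma$ with $\gamma\in\mf R$, and
\begin{equation}\label{eq:Ts}
\sT_{s_\alpha}=c_\alpha-1+c_{-\alpha}\tau_{s_\alpha}\qquad(\alpha\text{ simple}).
\end{equation}
By \cite[\S 3, \S 5]{Lus2} this is the algebra given by the Bernstein
presentation. In the notation of \cite[Proposition 2.2]{AMS},
$N_{s_\alpha}=\vec{\mb z}^{\,-\lambda(\alpha)}\sT_{s_\alpha}$ and
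$N_\gamma=\tau_\gamma$. It is finite over the central subalgebra
$\cO(T\times(\C^\times)^d)^W$. Since $d$ is arbitrary, the specializations
$\cH_{\vec z}$ include all choices of nonzero complex parameters. The central
character of an irreducible $\cH_{\vec z}$-module is regarded as a point of $T/W$.

Put $\mb z_j=e^{\mb r_j}$. An \emph{affine root} is a function
$a=\alpha+\pi im$ on $\ft$, with $\alpha\in R$ and $m\in\Z$, where $m$ must be even
if $\lambda^*(\alpha)=\lambda(\alpha)$. We write
\[
\dot a=\alpha,\qquad
k_a=\big(\lambda(\alpha)+(-1)^m\lambda^*(\alpha)\big)\cdot\vec{\mb r},\qquad
c_a=(a+k_a)/a .
\]
Notice that $k_a=k_{-a}$ is a nonzero linear form on $\C^d$. Pulled back to
$\ft\times\C^d$, the poles of $c_\alpha$ are the hyperplanes $a=0$ with
$\dot a=\alpha$, and the zeros of $c_{-\alpha}$ are the hyperplanes $a=k_a$ with
$\dot a=\alpha$. All of these are simple.

Let $\tW$ be the group of pairs consisting of an element of $W$ and a lift of it
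to an affine transformation of $\ft$. It is an extension of $W$ by the
translations $2\pi iY$. It permutes the set $R_\af$ of affine roots and preserves
$a\mapsto k_a$. It also stabilizes $i\ft_\R$, so it acts on $\ft_\R$ in such a way
that $\im\colon\ft\to\ft_\R$ is equivariant. We fix a $W$-invariant inner product
on $\ft_\R$, and then this action is proper and isometric.

For $a=\alpha+\pi im$ let $\bar a$ be the function $\alpha+\pi m$ on $\ft_\R$. The
hyperplanes $\bar a=0$ cut $\ft_\R$ into alcoves. We fix an alcove $A$, and call
$a$ positive if $\bar a>0$ on $A$. Then $\tW=W_\af\rtimes\Omega$, where $W_\af$ is
generated by the reflections $s_a$ and $\Omega$ is the stabilizer of $A$. The
closure $\bar A$ is a strict fundamental domain for $W_\af$.

The degenerate double affine Hecke algebra $\bH$ is the subalgebra of
$\C(\ft\times\C^d)\rtimes\C[\tW,\natural]$ generated by $\cO(\ft\times\C^d)$, the
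$\tau_\omega$ with $\omega\in\Omega$, and the elements \eqref{eq:Ts} for the simple
affine roots. Then
\begin{equation}\label{eq:rel}
\sT_{s_a}^2=1,\qquad \sT_{s_a}f-s_a(f)\sT_{s_a}=k_a\,(f-s_a(f))/a
\qquad f\in\cO(\ft\times\C^d).
\end{equation}
The braid relations hold, because they can be checked in graded Hecke algebras of
rank two \cite[\S 5]{Lus2}.

In both algebras we put $\sT_w=\tau_\omega\sT_{s_1}\cdots\sT_{s_l}$ for a reduced
expression $w=\omega s_1\cdots s_l$, with $\omega$ in $\mf R$ or $\Omega$. The
$\sT_w$ form a basis over the ring of regular functions, on either side, and
\begin{equation}\label{eq:lead}
\sT_w=\Big(\prod\nolimits_{b>0>w^{-1}b}c_{-b}\Big)\tau_w+
\text{terms with }\tau_y,\ \ell(y)<\ell(w).
\end{equation}
In $\bH$ the $\sT_w$ span a copy of $\C[\tW,\natural]$.

\subsection{Localization}\label{par:loc}\

In this paragraph $(\sH,\sW)$ is either $(\cH,W)$ or $(\bH,\tW)$. We work on
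$T\times\C^d$ or on $\ft\times\C^d$, and ``root'' means an element of $R$ or of
$R_\af$, respectively. Let $P_b=P_{-b}$ be the polar divisor of $c_b$, and let
$D_b$ be the zero divisor of $c_{-b}$. Then $s_b$ fixes $P_b$ pointwise,
$c_b+c_{-b}$ is holomorphic, and no two of the divisors $P_b$ ($b>0$) and $D_b$
(all $b$) share a component.

Fix $\vec r\in\C^d$ and a $\sW$-orbit $\Lambda$ in $T$ or $\ft$. For
$\mu\in\Lambda$ let $S_\mu$ be the ring of germs of holomorphic functions at
$(\mu,\vec r)$. It is a regular local ring, with unit $1_\mu$ and quotient field
$K_\mu$. We define
\[
\sH_\Lambda=\bigoplus\nolimits_{\mu\in\Lambda,\,w\in\sW}S_\mu\sT_w\;\subset\;
\mc K_\Lambda=\Big(\bigoplus\nolimits_{\mu\in\Lambda}K_\mu\Big)\rtimes\C[\sW,\natural].
\]
The following description goes back to \cite{GKV}.

\begin{lem}\label{lem:res}
A finite sum $f=\sum_wf_w\tau_w$ with $f_w\in K_\mu$ lies in $\sH_\Lambda$ if and
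only if, for all $w$ and all roots $b$:
\begin{enumerate}[\textup{(}i\textup{)}]
\item the poles of $f_w$ are simple and lie along divisors $P_{b'}$;
\item $f_w+f_{s_bw}$ has no pole along $P_b$;
\item $f_w$ vanishes along $D_b$ if $b>0>w^{-1}b$.
\end{enumerate}
\end{lem}
\begin{proof}
The conditions are $S_\mu$-linear and hold for $1_\mu\tau_\omega$ when
$\ell(\omega)=0$. To prove necessity, it suffices to show that they pass from $f$
to $g=f\sT_s$, for a simple reflection $s=s_a$. We have
\[
g_w=(f_w+f_{ws})\,c_{wa}-f_w .
\]
As $ws=s_{wa}w$, the factor $f_w+f_{ws}$ has no pole along $P_{wa}$. This gives
(i). For $b=\pm wa$, condition (ii) follows from
$g_w+g_{ws}=(f_w+f_{ws})(c_{wa}+c_{-wa}-1)$. For other $b$, the functions $c_{wa}$
and $c_{s_bwa}$ have no pole along $P_b$ and agree there, so (ii) for $f$ implies
(ii) for $g$. Finally let $b>0>w^{-1}b$, so that $f_w$ vanishes along $D_b$. If
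$b\neq-wa$, then $(ws)^{-1}b<0$ and $f_{ws}$ vanishes along $D_b$. If $b=-wa$, then
$c_{wa}$ vanishes along $D_b$. This gives (iii).

Conversely, let $f$ satisfy the conditions, and let $w$ have maximal length with
$f_w\neq0$. If $b>0$ and $w^{-1}b>0$, then $\ell(s_bw)>\ell(w)$, so by (ii) $f_w$
has no pole along $P_b$. With (i) and (iii) we see that
$f_w/\prod_{b>0>w^{-1}b}c_{-b}$ has no poles at all, so it lies in $S_\mu$. By
\eqref{eq:lead} we can remove the term $f_w\tau_w$ by subtracting an element of
$S_\mu\sT_w$. We conclude by induction.
\end{proof}

The conditions are also preserved by right multiplication with
$g\in\bigoplus_\mu S_\mu$, because $w(g)$ and $s_bw(g)$ agree on $P_b$. Hence
$\sH_\Lambda$ is a subalgebra of $\mc K_\Lambda$ and an $\sH$-bimodule. It is flat
as a right $\sH$-module, because $S_\mu$ is flat over the regular functions. The
space $1_\mu\sH_\Lambda1_{\mu'}$ has finite rank and is a direct summand of a free
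$S_\mu$-module, so it is finite free over $S_\mu$. The ring
\[
Z=\Big(\prod\nolimits_{\mu\in\Lambda}S_\mu\Big)^{\sW}\cong S_\mu^{\sW_\mu}
\]
acts centrally on $\sH_\Lambda$. It is a Henselian Noetherian local ring of
dimension $n+d$, and $S_\mu$ is finite over it. For $\sH=\cH$, the algebra
$\cH_\Lambda$ is obtained from $\cH$ by flat base change from
$\cO(T\times(\C^\times)^d)^W$ to $Z$.

By a \emph{weight module} we mean an $\sH$-module $M$ on which the variables act
via $\vec r$, and which is a direct sum of finite dimensional generalized weight
spaces $M_\mu$ for $\cO(T)$ or $\cO(\ft)$. If the weights lie in $\Lambda$, then
$\sH_\Lambda\otimes_\sH M=M$. So $M$ is an $\sH_\Lambda$-module, with
$1_\mu M=M_\mu$. Conversely, every simple $\sH_\Lambda$-module is a weight module,
because $1_\mu\sH_\Lambda1_\mu$ is finite over the local ring $Z$.

From now on $\Lambda$ is a $\tW$-orbit in $\ft$. For $w\in\tW$ and $\mu\in\Lambda$
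we put
\[
g_{w,\mu}=\prod\nolimits_a(a-k_a)\in S_\mu ,
\]
where $a$ runs over the affine roots such that $a(\mu)=k_a(\vec r)$ and such that
$a$ and $wa$ have opposite signs.

\begin{lem}\label{lem:int}
\enuma{
\item $g_{w,\mu}=xy$ for some $x\in1_\mu\bH_\Lambda1_{w\mu}$ and
$y\in1_{w\mu}\bH_\Lambda1_\mu$.
\item If the product $g_{w,\mu}$ is empty, then $\tau_w1_\mu$ and
$1_\mu\tau_w^{-1}$ lie in $\bH_\Lambda$.
\item There are only finitely many irreducible weight modules with weights in
$\Lambda$.
}
\end{lem}
\begin{proof}
(a,b) Write $g_{w,\mu}=g_+g_-$, according to the sign of $a$. By Lemma
\ref{lem:res}, $x=g_+\tau_w^{-1}$ and $y=\tau_wg_-$ lie in $\bH_\Lambda$.\\
(c) Fix $\mu$. Only finitely many $a$ satisfy $a(\mu)=k_a(\vec r)$. If $wa$ and
$w'a$ have the same sign for all these $a$, then $M_{w\mu}\cong M_{w'\mu}$ for
every weight module $M$, by part (b). So there is a finite subset of $\Lambda$
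which contains a weight of every irreducible module. Each algebra
$1_{\mu'}\bH_\Lambda1_{\mu'}$ has finitely many simple modules.
\end{proof}

\subsection{Irreducible modules}\label{par:irr}\

For $\nu\in\bar A$ let $\Pi_\nu$ be the set of simple affine roots with
$\bar a(\nu)=0$. The stabilizer $\tW_\nu$ is finite, and is generated by
$\Omega_\nu$ and the $s_a$ with $a\in\Pi_\nu$. Hence
\[
\bH_\nu=\bigoplus\nolimits_{w\in\tW_\nu}\cO(\ft\times\C^d)\,\sT_w
\]
is a subalgebra of $\bH$. It is a twisted graded Hecke algebra, centred at
$i\nu\in\ft$. Let $C_\nu\subset\ft_\R$ be the cone spanned by the $-\dot a^\vee$
with $a\in\Pi_\nu$. This is the normal cone of $\bar A$ at $\nu$: the point of
$\bar A$ nearest to $v$ is $\nu$ if and only if $v-\nu\in C_\nu$.

\begin{defn}\label{def:temp}
A \emph{tempered pair} at $\vec r$ is a pair $\xi=(\nu,\sigma)$, where
$\nu\in\bar A$ and $\sigma$ is an irreducible $\bH_\nu$-module on which
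$\vec{\mb r}$ acts as $\vec r$, such that $\im\mu-\nu\in C_\nu$ for all weights
$\mu$ of $\sigma$. We put
\[
\delta(\xi)=\|\im\mu-\nu\|,\qquad \Delta(\xi)=\bH\otimes_{\bH_\nu}\sigma .
\]
\end{defn}

The number $\delta(\xi)$ does not depend on $\mu$, because the weights of $\sigma$
lie in one $\tW_\nu$-orbit. The group $\Omega$ acts on tempered pairs via
conjugation with the $\tau_\omega$, and this does not change $\Delta(\xi)$.

Let $W^\nu\ni1$ be a set of representatives for $\tW/\tW_\nu$ with $w\Pi_\nu>0$.
For any finite dimensional $\bH_\nu$-module $\sigma$,
\begin{equation}\label{eq:ind}
\bH\otimes_{\bH_\nu}\sigma=\bigoplus\nolimits_{w\in W^\nu}\sT_w\otimes\sigma .
\end{equation}
By \eqref{eq:rel} this is a union of finite partial sums which are stable under
$\cO(\ft)$. Its weights, with multiplicities, are the $w\mu$ with $w\in W^\nu$ and
$\mu$ a weight of $\sigma$. In particular $\Delta(\xi)$ is a weight module.

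\begin{thm}\label{thm:Langlands}
\enuma{
\item $\Delta(\xi)$ has a unique irreducible quotient $L(\xi)$.
\item The map $\xi\mapsto L(\xi)$ is a bijection from the $\Omega$-orbits of
tempered pairs to the irreducible weight modules of $\bH$ at $\vec r$.
\item If $L(\xi')$ is a subquotient of $\ker(\Delta(\xi)\to L(\xi))$, then
$\delta(\xi')>\delta(\xi)$.
}
\end{thm}
\begin{proof}
We define the \emph{distance} of $\mu\in\ft$ to be the distance from $\im\mu$ to
$\bar A$. Its \emph{foot} is the point of $\bar A$ nearest to $\im\mu$. Both
notions are compatible with the action of $\Omega$.

Let $\xi=(\nu,\sigma)$, let $\mu$ be a weight of $\sigma$, and let $w\in W^\nu$.
Then $\im(w\mu)=w\nu-\sum_{a\in\Pi_\nu}x_a(w\dot a)^\vee$ with $x_a\geq0$. The
function $\overline{wa}$ vanishes at $w\nu$ and is nonnegative on $\bar A$. So for
$v\in\bar A$ we have $\langle v-w\nu,(w\dot a)^\vee\rangle\geq0$, and
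\begin{equation}\label{eq:ineq}
\|v-\im(w\mu)\|^2\geq\|v-w\nu\|^2+\delta(\xi)^2 .
\end{equation}
Thus $w\mu$ has distance at least $\delta(\xi)$. In case of equality its foot is
$w\nu$, which then lies in $\bar A\cap\tW\nu=\Omega\nu$. That foot equals $\nu$
only for $w=1$. Hence $1\otimes\sigma$ is the sum of the weight spaces of
$\Delta(\xi)$ with distance $\delta(\xi)$ and foot $\nu$.

(a) The subspace $1\otimes\sigma$ generates $\Delta(\xi)$ and is irreducible over
$\bH_\nu$. So a submodule is proper if and only if it has no weight with distance
$\delta(\xi)$ and foot $\nu$. Therefore the sum $N$ of all proper submodules is
proper.\\
(c) As $N$ is stable under the $\tau_\omega$, all its weights have distance larger
than $\delta(\xi)$. On the other hand, $L(\xi')$ has a weight with distance
$\delta(\xi')$.\\
(b) From $L(\xi)$ we recover $\delta(\xi)$ as the least distance of a weight,
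$\Omega\nu$ as the set of feet of the weights with that distance, and $\sigma$ as
the sum of the corresponding weight spaces with foot $\nu$. This proves
injectivity.

Let $L$ be any irreducible weight module. Its weights lie in one $\tW$-orbit.
Since the alcoves are locally finite, some weight $\mu$ has minimal distance
$\delta$. Let $\nu$ be its foot, and let $\sigma$ be an irreducible submodule of
the finite dimensional $\bH_\nu$-module $\bH_\nu L_\mu$. Every weight $\mu'$ of
$\sigma$ lies in $\tW_\nu\mu$, so $\|\im\mu'-\nu\|=\delta$. By the minimality of
$\delta$, the foot of $\mu'$ is $\nu$. Hence $(\nu,\sigma)$ is a tempered pair, and
$L$ is a quotient of $\Delta(\nu,\sigma)$.
\end{proof}

\section{Twisted affine Hecke algebras}\label{sec:AHA}

In this section we fix $\vec r\in\C^d$ and put $z_j=e^{r_j}$.

\subsection{The Knizhnik--Zamolodchikov functor}\label{par:KZ}\

Fix a point $v_0\in A$ and put $C=\max_a|\im k_a(\vec r)|$. We call $\mu\in\ft$
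\emph{deep} if $\alpha(v_0-\im\mu)>C$ for all $\alpha\in R^+$. This is an open
condition on $(\mu,\vec r)$. From $\bar a(v_0)=\bar a(\im\mu)+\dot a(v_0-\im\mu)$
we get
\begin{equation}\label{eq:deep}
\mu\text{ deep},\ a(\mu)=k_a(\vec r)\quad\Longrightarrow\quad
a\text{ and }\dot a\text{ have the same sign}.
\end{equation}
Let $\Lambda\subset\ft$ be a $\tW$-orbit and let $\chi=\exp\Lambda$, a $W$-orbit in
$T$. A \emph{deep section} is a set $\Sigma\subset\Lambda$ of deep points which
$\exp$ maps bijectively to $\chi$. We choose one, and put
$e=\sum_{\mu\in\Sigma}1_\mu$.

For $\mu,\mu'\in\Sigma$, the projection $\tW\to W$ is a bijection from
$\{w:w\mu'=\mu\}$ to $\{w:w\exp\mu'=\exp\mu\}$. Together with
$S_\mu\cong S_{\exp\mu}$, it gives an algebra isomorphism
\begin{equation}\label{eq:K}
e\,\mc K_\Lambda\,e\cong\mc K_\chi .
\end{equation}

\begin{prop}\label{prop:KZ}
\enuma{
\item The map \eqref{eq:K} restricts to an isomorphism
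$e\bH_\Lambda e\cong\cH_\chi$.
\item Up to isomorphism, the exact functor $\KZ\colon M\mapsto eM$, from weight
modules with weights in $\Lambda$ to finite dimensional $\cH_{\vec z}$-modules, is
independent of $\Sigma$.
\item $\KZ$ gives a bijection between the irreducible modules that it does not
kill and the irreducible $\cH_{\vec z}$-modules with central character $\chi$.
Every composition factor of $\KZ(M)$ comes from an irreducible subquotient of $M$.
}
\end{prop}
\begin{proof}
(a) We compare the conditions of Lemma \ref{lem:res} for
$\sum_{w\mu'=\mu}f_w\tau_w$, where $\mu,\mu'\in\Sigma$. The divisors $P_\alpha$ and
$D_\alpha$ pull back to the unions of the $P_a$ and of the $D_a$ with
$\dot a=\alpha$. So the conditions (i) and (ii) are the same on both sides. If
$D_a$ passes through $(\mu,\vec r)$, then $D_{w^{-1}a}$ passes through
$(\mu',\vec r)$. By \eqref{eq:deep}, $a>0>w^{-1}a$ is then equivalent to
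$\dot a>0>w^{-1}\dot a$. So the conditions (iii) agree as well.\\
(b) If $w$ is a translation and both $\mu$ and $w\mu$ are deep, then $g_{w,\mu}$ is
an empty product by \eqref{eq:deep}. The resulting isomorphisms
$\tau_w\colon M_\mu\to M_{w\mu}$ from Lemma \ref{lem:int}.b intertwine the actions
of $\cH_\chi$ for two deep sections.\\
(c) These are general properties of the functor $M\mapsto eM$ for an idempotent
$e$.
\end{proof}

\subsection{Projective dimensions}\label{par:pd}\

We use the Iwahori--Matsumoto presentation \cite[\S 3]{Lus2}. The algebra
$\cH_{\vec z}$ contains the Iwahori--Hecke algebra of the affine Coxeter group
$\Z R\rtimes W^\circ$, which should not be confused with $W_\af$. The parameter of
a simple reflection $s_\alpha\in W^\circ$ is $\vec z^{\,2\lambda(\alpha)}$. The
additional Coxeter generator of an irreducible component with highest coroot
$\alpha^\vee$ has parameter $\vec z^{\,2\lambda^*(\alpha)}$.

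A set $J$ of Coxeter generators that generates a finite group gives a finite
dimensional Hecke algebra $\cH_J\subset\cH_{\vec z}$. We call these the
\emph{finite parabolic subalgebras}. The algebra $\cH_{\vec z}$ is free over
$\cH_J$, and contains $\cH_J$ as a direct summand of bimodules. The resolution in
the next proof is well-known, compare \cite{OpSo}.

\begin{lem}\label{lem:pd}
\enuma{
\item For an $\cH_{\vec z}$-module $N$ the following are equivalent: $N$ has finite
projective dimension; $N$ is projective over every $\cH_J$; $N$ has projective
dimension at most $n$.
\item The following are equivalent: all irreducible $\cH_{\vec z}$-modules have
finite projective dimension; $\cH_{\vec z}$ has finite global dimension; all
$\cH_J$ are semisimple.
}
\end{lem}
\begin{proof}
(a) The first property implies the second, because $\cH_J$ is a symmetric algebra
and $\cH_{\vec z}$ is free over it. Assume the second. Let
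$X_0=X\cap(R^\vee)^\perp$, and let $\cH_i$ be the Iwahori--Hecke algebras of the
irreducible components $(W_i,S_i)$ of $\Z R\rtimes W^\circ$. Then $\cH_{\vec z}$
arises from $\cH'=\C[X_0]\otimes\bigotimes_i\cH_i$ by two crossed products with
finite groups. By Maschke's argument it suffices to bound the projective dimension
over $\cH'$.

Consider the complex of bimodules $\bigoplus_{J\subset S_i}\cH_i\otimes_{\cH_J}\cH_i$,
graded by $|J|$, with the alternating sum of the natural surjections as
differential. The term for $J$ is $\bigoplus_w\sT_w\otimes\cH_i$, where $w$ runs
over the shortest representatives of the cosets in $W_i/W_J$. We filter by
$\ell(w)$. The graded piece belonging to $w$ is $\cH_i$ tensored with the complex
of all subsets of $\{s\in S_i:\ell(ws)>\ell(w)\}$. That set is nonempty because
$W_i$ is infinite, so the complex is exact. It is a resolution, of length
$|S_i|-1$, of the term $\cH_i$ for $J=S_i$.

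We tensor these resolutions with each other and with the Koszul resolution of
$\C[X_0]$. That gives a resolution of $\cH'$, of length $n$, by sums of bimodules
$\cH'\otimes_{\cH_J}\cH'$ with $W_J$ finite. It splits as a complex of right
modules. Applying $\otimes_{\cH'}N$ we obtain a projective resolution of $N$ of
length $n$.\\
(b) The global dimension of a Noetherian ring which is finite over its centre is
the supremum of the projective dimensions of its simple modules \cite{Rai}. With
part (a), the first two properties are equivalent and follow from the third.
Conversely, assume finite global dimension and let $U$ be an $\cH_J$-module. By
part (a), $\cH_{\vec z}\otimes_{\cH_J}U$ is projective over $\cH_J$, and it
contains $U$ as a direct summand. Hence $\cH_J$ is semisimple.
\end{proof}

\begin{thm}\label{thm:crit}
For a $\tW$-orbit $\Lambda$ and $\chi=\exp\Lambda$, the following are equivalent:
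\begin{enumerate}[\textup{(}i\textup{)}]
\item $\KZ$ kills no irreducible weight module with weights in $\Lambda$;
\item all irreducible $\cH_{\vec z}$-modules with central character $\chi$ have
finite projective dimension.
\end{enumerate}
\end{thm}
\begin{proof}
(i) $\Rightarrow$ (ii). Let $\bH_{\vec r}$ and $\mc A$ be the quotients of $\bH$
and $\bH_\Lambda$ by the elements $\mb r_j-r_j$. We have $1_\mu\in\mc Ae\mc A$ for
all $\mu$, for otherwise the cyclic module $\mc A1_\mu/\mc Ae\mc A1_\mu$ would have
a simple quotient killed by $e$. Hence $e\mc A=\bigoplus_\mu e\mc A1_\mu$ is a
projective left $e\mc Ae$-module. By Proposition \ref{prop:KZ}.a it is flat as a
left $\cH_{\vec z}$-module. It is also flat as a right $\bH_{\vec r}$-module.

Filter $\bH_{\vec r}$ by the degree of polynomials on $\ft$. By \eqref{eq:rel}, the
associated graded algebra is a crossed product of $\cO(\ft)\otimes\C[Y]$ with the
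finite group $W$. Hence $\bH_{\vec r}$ has finite global dimension
\cite[\S 7.5--7.6]{McRo}. Let $L$ be an irreducible weight module with weights in
$\Lambda$, and let $P_\bullet$ be a finite projective resolution of $L$ over
$\bH_{\vec r}$. Then $e\mc A\otimes_{\bH_{\vec r}}P_\bullet$ is a finite flat
resolution of $\KZ(L)$ over $\cH_{\vec z}$. As $\cH_{\vec z}$ is Noetherian,
$\KZ(L)$ has finite projective dimension. Now use Proposition \ref{prop:KZ}.c.

(ii) $\Rightarrow$ (i). Put $\mc B=e\bH_\Lambda e\cong\cH_\chi$ and fix
$\mu\in\Lambda$. We will show that $1_\mu\in\bH_\Lambda e\bH_\Lambda$, which
implies (i).

First we prove that the $\mc B$-module $N=e\bH_\Lambda1_\mu$ is projective. By
Lemma \ref{lem:pd}.a, a simple $\mc B$-module has projective dimension at most $n$
over $\cH_{\vec z}$. So it has projective dimension at most $n+d$ over $\cH$, and
by flat base change also over $\mc B$. Let $\mb x=(x_1,\ldots,x_{n+d})$ be a system
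of parameters of $Z$. It is a regular sequence on $N$, because $N$ is a sum of
finite free modules over the regular rings $S_{\mu'}$ with $\mu'\in\Sigma$. The
$x_i$ kill every simple $\mc B$-module $L$, so the connecting maps give an
injection
\[
\Ext^1_{\mc B}(N,L)\hookrightarrow\Ext^{n+d+1}_{\mc B}(N/\mb xN,L).
\]
The right hand side is zero, since $N/\mb xN$ has finite length. As $\mc B$ is
finite over the Henselian local ring $Z$, $N$ has a projective cover. Its kernel
has no simple quotient, so $N$ is projective.

It follows that the multiplication map
\[
m\colon1_\mu\bH_\Lambda e\otimes_{\mc B}e\bH_\Lambda1_\mu\longrightarrow
1_\mu\bH_\Lambda1_\mu
\]
is a homomorphism between finite free $S_\mu$-modules. Take $w\in\tW$ with
$w\mu\in\Sigma$, and write $g_{w,\mu}=xy$ as in Lemma \ref{lem:int}.a. Then
$g_{w,\mu}$ kills the cokernel of $m$. It also kills the kernel, because
$g_{w,\mu}u=x\otimes y\,m(u)$ for every $u$ in the domain. So both modules have the
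same rank, and $\det m$ divides a power of each such $g_{w,\mu}$.

These $g_{w,\mu}$ have no common prime factor. Indeed, let $a(\mu)=k_a(\vec r)$.
The image of $w$ in $W$ can be prescribed, so we can arrange that $w\dot a$ has the
same sign as $a$. By \eqref{eq:deep} at $w\mu$, the affine root $wa$ has that sign
too. Then $a-k_a$ does not divide $g_{w,\mu}$, as distinct affine roots have
distinct divisors $D_a$. We conclude that $\det m$ is a unit and that $m$ is
surjective.
\end{proof}

Theorems \ref{thm:Langlands} and \ref{thm:crit}, Proposition \ref{prop:KZ} and
Lemma \ref{lem:pd} together give the following classification.

\begin{thm}\label{thm:general}
Let $\xi$ run over the $\Omega$-orbits of tempered pairs at $\vec r$.
\enuma{
\item The nonzero modules among the $\KZ(L(\xi))$ are irreducible and pairwise
non-isomorphic, and they exhaust $\Irr(\cH_{\vec z})$. The class
$[\KZ(\Delta(\xi))]-[\KZ(L(\xi))]$ is a sum of classes $[\KZ(L(\xi'))]$ with
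$\delta(\xi')>\delta(\xi)$.
\item All the $\KZ(L(\xi))$ are nonzero if and only if $\cH_{\vec z}$ has finite
global dimension, if and only if all the $\cH_J$ are semisimple.
}
\end{thm}

\section{Langlands parameters}\label{sec:L}

Let $\Phi=\Phi_{\mathrm e}(\cG(F))^{\fs^\vee}$. By
\cite[Propositions 3.14 and 3.15]{AMS}, after the choice of a bounded basepoint,
$\cH(\fs^\vee,\vec{\mb z})$ is an algebra $\cH$ as in Paragraph \ref{par:def}. Here
$T=T_{\fs^\vee}$, $W=W_{\fs^\vee}$, and $R=R_1\sqcup\cdots\sqcup R_d$ is an
orthogonal $W$-stable decomposition. On $R_j$ the functions $\lambda,\lambda^*$
involve only the variable $\mb z_j$.

\subsection{Standard modules}\label{par:std}\

Let $t\in T_\un$. The gradients of the affine roots that vanish at a lift of $t$
form a root system $R_t$, with positive system $R_t^+=R_t\cap R^+$. Let
\[
\bH_t\subset\C(\ft\times\C^d)\rtimes\C[W_t,\natural]
\]
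be the twisted graded Hecke algebra built from $R_t^+$ and the parameters $k_a$ as
in \eqref{eq:Ts}, with $W_t$ acting linearly on $\ft$. It is the algebra
$\bH(\phi_b,v,q\epsilon,\vec{\mb r})$ of \cite[\S 3.1]{AMS}, for the bounded
cuspidal parameter given by $t$. We fix one $t$ in each $W$-orbit in $T_\un$.

We need four facts from \cite{AMS}.

\begin{enumerate}[(F1)]
\item \emph{Reduction} \cite[Theorems 2.5 and 2.11, proof of Theorem 3.18]{AMS}.
Let $\vec r$ be real, and let $\bar E$ be a finite dimensional
$\cH_{\vec z}$-module with weights in $Wt\exp(\ft_\R)$. Let $E$ be the sum of its
generalized weight spaces with weights in $t\exp(\ft_\R)$. The maps
$x\mapsto t\exp x$ and $\tau_w\mapsto\tau_w$ make $E$ an $\bH_t$-module with real
weights, and $\bar E\mapsto E$ is an equivalence of categories. The weights of
$\bar E$ are the $w(t\exp x)$, with $x$ a weight of $E$ and $w$ in a fixed set of
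representatives for $W/W_t$ such that $wR_t^+\subset R^+$.

\item \emph{Parameters} \cite[Theorem 3.8 and its proof]{AMS}. We have
$\Phi=\bigsqcup_t\Phi_t$, where $\Phi_t$ is in bijection with the conjugacy classes
of triples $(\sigma_0,y,\rho)$ for $\bH_t$ with $\sigma_0\in\ft_\R$. A parameter is
bounded if and only if $\sigma_0=0$. For $p\in\Phi_t$ and $\vec r\in\C^d$ there is
a standard $\bH_t$-module $E(p,\vec r)$. For real $\vec r$ it corresponds to
$\bar E(p,\vec z)$ via (F1).

\item \emph{Families} \cite[\S 1.1 and Proposition 1.8.f]{AMS}. The $E(p,\vec r)$
are specializations of one equivariant homology module, which is projective over
its coefficient ring \cite[Proposition 8.6]{Lus1}. So they are the fibres of an
algebraic vector bundle on $\C^d$ with an action of $\bH_t$. Their weights lie in
$W_t(\sigma_0+\sum_jr_jh_j)$, where $h_j\in Y$ is the $j$-th component of the
cocharacter $\vec\chi_{\phi,v}$ from \cite{AMS}.

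\item \emph{Tempered modules} \cite[Proposition 1.8.a,b,e]{AMS}. Suppose that
$\im r_j>0$ for all $j$. Then $p\mapsto E(p,\vec r)$ is a bijection from $\Phi_t$ to
the set of irreducible $\bH_t$-modules at $\vec r$ whose weights have imaginary
parts in the cone spanned by the $-\alpha^\vee$, $\alpha\in R_t^+$.
\end{enumerate}

Let us comment on these formulations. In \cite{AMS}, (F4) is stated with real
parts, for $\Re r_j>0$ and $\sigma_0\in i\ft_\R$. We have applied it to
$(-i\sigma_0,-i\vec r)$ and rescaled $\ft\times\C^d$ by $i$. That is allowed
because the equivariant homology module is graded. The element $h_j$ is a
difference of neutral elements of two $\mf{sl}_2$-triples in the $j$-th factor of
the centralizer of $\sigma_0$. So it is a combination of coroots $\alpha^\vee$ with
$\alpha\in R_j$ and $\alpha(\sigma_0)=0$. In particular $h_j$ is orthogonal to
$\sigma_0$. Finally, in (F1) one may normalize the $\tau_s$ by writing $c_\alpha$ on
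the left of $1+\tau_s$ instead of on the right, in both algebras. This conjugates
the action on $E$ by an invertible holomorphic function, so it gives an isomorphic
functor.

For $p\in\Phi_t$ we put
\[
s(p,\vec z)=t\exp(\sigma_0)\prod\nolimits_jh_j(z_j)\in T,\qquad
m_j(p)=\sum\nolimits_{\alpha\in R_j}\alpha(h_j)^2 .
\]
We call $Ws(p,\vec z)$ the central character of $p$ at $\vec z$. The order on
$\Phi$ is
\begin{equation}\label{eq:order}
p\prec p'\iff m_j(p)\leq m_j(p')\text{ for all }j,\text{ not all with equality}.
\end{equation}

Next we move $\bH_t$ inside $\bH$. Choose a lift $i\nu_0$ of $t$ with
$\alpha(v_0-\nu_0)>0$ for all $\alpha\in R^+$. An affine root that vanishes at
$i\nu_0$ then has the sign of its gradient. Choose $u\in W_\af$ with
$\nu:=u\nu_0\in\bar A$. After multiplying $u$ by an element of $(W_\af)_\nu$, we may
assume that it preserves the signs of these affine roots. The translation by
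$i\nu_0$, followed by conjugation with $\tau_u$, identifies $\bH_t$ with $\bH_\nu$.
For all $\vec r\in\C^d$ we define
\[
\Delta(p,\vec r)=\bH\otimes_{\bH_\nu}E(p,\vec r).
\]

\begin{prop}\label{prop:Laurent}
Let $p\in\Phi$.
\enuma{
\item For real $\vec r$ we have $\KZ(\Delta(p,\vec r))\cong\bar E(p,\vec z)$.
\item For $\eta\in\cH$, the function
$\Theta(\vec r)=\tr\big(\eta,\KZ(\Delta(p,\vec r))\big)$ on $\C^d$ is a Laurent
polynomial in $e^{r_1},\ldots,e^{r_d}$.
}
\end{prop}
\begin{proof}
(a) Here $C=0$, so we can choose a deep section $\Sigma$ which contains all
$\mu\in\Lambda$ with $\im\mu=\nu_0$. The $\bH_t$-module attached to
$\KZ(\Delta(p,\vec r))$ by (F1) is then the sum of the weight spaces of
$\Delta(p,\vec r)$ for these $\mu$. For such a $\mu$, the equation
$a(\mu)=k_a(\vec r)$ forces $\bar a(\nu_0)=0$. So $g_{u,\mu}$ is an empty product.
By Lemma \ref{lem:int}.b, $\tau_u$ maps our $\bH_t$-module isomorphically to the sum
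of the weight spaces with imaginary part $\nu$. By \eqref{eq:ind} that sum is
$1\otimes E(p,\vec r)$.

(b) \emph{Step 1: $\Theta$ is entire.} The weights of $\Delta(p,\vec r)$ lie in a
set $\Lambda(\vec r)$, which consists of the values at $\vec r$ of one $\tW$-orbit
of affine maps $\C^d\to\ft$. These maps have finitely many linear parts, and those
send $\Z^d$ to $Y$. Fix $\vec r_0$ and a deep section $\Sigma$ of
$\Lambda(\vec r_0)$. For $\vec r$ near $\vec r_0$, the points of $\Lambda(\vec r)$
close to $\Sigma$ form a deep section.

Let $\mc F$ be the field of meromorphic functions on $\ft\times\C^d$ generated by
the coordinates, the $\theta_x\circ\exp$ and the $e^{\mb r_j}$. Write
$\eta=\sum_{w\in W}\eta_w\tau_w$. For $\mu\in\Sigma$ we can use \eqref{eq:lead} to
write
\begin{equation}\label{eq:f}
\sum\nolimits_{w\in\tW_\mu}\eta_w\tau_w=\sum\nolimits_{w\in\tW}f_{\mu,w}\sT_w ,
\qquad f_{\mu,w}\in\mc F ,
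\end{equation}
where on the left $\eta_w$ refers to the image of $w$ in $W$. The left hand side
represents $1_\mu\eta1_\mu$, so by Proposition \ref{prop:KZ}.a the finitely many
nonzero $f_{\mu,w}$ are holomorphic near $(\mu,\vec r_0)$. For $\mu'$ close to $\mu$
we have $\tW_{\mu'}\subset\tW_\mu$. Hence multiplying \eqref{eq:f} with $1_{\mu'}$ on
both sides gives $1_{\mu'}\eta1_{\mu'}$. Let $Q_\mu$ be the projection of
$\Delta(p,\vec r)$ onto the sum of the weight spaces with weights close to $\mu$.
We obtain
\begin{equation}\label{eq:Theta}
\Theta(\vec r)=\sum\nolimits_{\mu\in\Sigma}\sum\nolimits_w
\tr\big(f_{\mu,w}\,Q_\mu\sT_wQ_\mu\big)\qquad\text{for }\vec r\text{ near }\vec r_0.
\end{equation}
These traces can be computed in one finite $\cO(\ft)$-stable partial sum of
\eqref{eq:ind}. By (F3), the matrices of $\cO(\ft)$ and of the $\sT_w$ are regular
functions of $\vec r$, in a local trivialization. By the holomorphic functional
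calculus, \eqref{eq:Theta} is holomorphic.

\emph{Step 2: $\Theta$ lies in the field
$\mc F_0=\C(r_1,\ldots,r_d,e^{r_1},\ldots,e^{r_d})$.} Choose $\vec r_0$ at which the
affine maps from Step 1 take distinct values. Then only one weight $\mu(\vec r)$ is
close to $\mu$. The projection $Q_\mu$ is rational in $\vec r$, and $f=f_{\mu,w}$
acts on its image through a finite part of the Taylor series of $f$ at
$\mu(\vec r)$. Write $f=f_1/f_2$, where $f_1,f_2$ are polynomials in the generators
of $\mc F$. The Taylor coefficients of $f_1$ and $f_2$ at $\mu(\vec r)$ lie in
$\mc F_0$. Those of $f$ form the unique solution of the linear equations
$f_2f=f_1$, so they lie in $\mc F_0$ too. Now use \eqref{eq:Theta}.

\emph{Step 3.} The element $\eta$ is a root of a monic polynomial with coefficients
in $\cO(T\times(\C^\times)^d)^W$. Evaluating the coefficients at
$(s(p,\vec z),\vec z)$, we get a monic polynomial over
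$\mc P=\C[e^{\pm r_1},\ldots,e^{\pm r_d}]$ which vanishes at all eigenvalues of
$\eta$. By Step 1 for $\eta=1$, the dimension of the module is constant. So $\Theta$
is a sum of a fixed number of roots of that polynomial, and is integral over
$\mc P$. The $r_j$ are algebraically independent over $\mc P$, so $\mc P$ is
integrally closed in $\mc F_0$. Hence $\Theta\in\mc P$.
\end{proof}

For every $\vec z\in(\C^\times)^d$ we now define $\bar E(p,\vec z)$ as
$\KZ(\Delta(p,\vec r))$, for any $\vec r$ with $e^{r_j}=z_j$. By Proposition
\ref{prop:Laurent}, its class in the Grothendieck group does not depend on
$\vec r$, and is determined by the standard modules of \cite{AMS}.

\subsection{Parametrization of irreducible representations}\label{par:main}\

Recall that $B_j$ is the set of values of $\mb z_j$ at which some finite parabolic
subalgebra belonging to $R_j$ is not semisimple. Every $\cH_J$ is a tensor product
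over $j$ of such algebras. So all $\cH_J$ are semisimple if and only if
$z_j\notin B_j$ for all $j$.

A finite Hecke algebra is semisimple if and only if none of its Schur elements
vanishes \cite[Theorem 7.4.7]{GePf}. Up to units, the Schur elements are products
of cyclotomic polynomials evaluated at monomials in the square roots of the
parameters \cite[Theorem 4.2.5]{Chl}. They do not vanish at $z_j=1$. Hence $B_j$ is
a finite set of roots of unity, and $1\notin B_j$. If $R_j$ is nonempty then so is
$B_j$, because a Hecke algebra of rank one with parameter $-1$ is not semisimple.

Let $\ft_\R^+$ be the closed dominant chamber, and let $\ft_\R^-$ be the cone
spanned by the negative coroots. As in \cite[Definition 2.6]{AMS}, a module is
\emph{tempered} if $\log|t'|\in\ft_\R^-$ for all its weights $t'$. It is
\emph{essentially discrete series} if all $\log|t'|$ lie in the interior of
$\ft_\R^-+R^\perp$.

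\begin{thm}\label{thm:main}
Let $\vec z\in(\C^\times)^d$.
\enuma{
\item There are a unique subset $\Phi_{\vec z}\subset\Phi$ and a unique bijection
$\Phi_{\vec z}\to\Irr(\cH_{\vec z})$, $p\mapsto\bar M(p,\vec z)$, which satisfy
\eqref{eq:tri}. This bijection preserves central characters.
\item Only finitely many $p\in\Phi$ have a given central character $\chi$ at
$\vec z$. They all lie in $\Phi_{\vec z}$ if and only if all irreducible
$\cH_{\vec z}$-modules with central character $\chi$ have finite projective
dimension.
\item $\Phi_{\vec z}=\Phi$ if and only if $z_j\notin B_j$ for all $j$. Otherwise
there is no bijection $\Phi\to\Irr(\cH_{\vec z})$ which preserves central
characters.
\item For $\vec z\in\R_{>0}^d$, the bijection is that of \cite[Theorem 3.18]{AMS}.
\item For $\zeta\in X_{\mathrm{nr}}({}^L\cG)$ we have
$\zeta\Phi_{\vec z}=\Phi_{\vec z}$ and
$\bar M(\zeta p,\vec z)=\zeta\otimes\bar M(p,\vec z)$.
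\item Suppose that $|z_j|>1$ for all $j$, and let $p=(\phi,\rho)\in\Phi$. Then
$\phi$ is bounded if and only if $\bar M(p,\vec z)$ is tempered. Further, $\phi$ is
discrete if and only if $\bar M(p,\vec z)$ is essentially discrete series and $R$
has rank $\dim T-\dim X_{\mathrm{nr}}({}^L\cG)$.
}
\end{thm}
\begin{proof}
(a) Choose logarithms $r_j$ of the $z_j$ with $\im r_j>0$. We have
$\bar A/\Omega\cong\ft_\R/\tW\cong T_\un/W$, and $\Omega_\nu$ acts on $\bH_\nu$ by
inner automorphisms. So by (F2) and (F4), the map
\[
p\mapsto\xi_p=(\nu,E(p,\vec r))
\]
is a bijection from $\Phi$ to the set of $\Omega$-orbits of tempered pairs. We put
\[
\bar M(p,\vec z)=\KZ(L(\xi_p)),\qquad
\Phi_{\vec z}=\{p\in\Phi:\bar M(p,\vec z)\neq0\}.
\]
By Theorem \ref{thm:general}.a this gives a bijection with $\Irr(\cH_{\vec z})$. It
preserves central characters by (F3).

None of these modules depends on the inner product on $\ft_\R$. For any
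$b_1,\ldots,b_d>0$ there is a $W$-invariant inner product whose quadratic form on
the span of the coroots is $\sum_jb_j\sum_{\alpha\in R_j}\alpha^2$. For that choice,
(F3) gives
\[
\delta(\xi_p)^2=\sum\nolimits_jb_j(\im r_j)^2\,m_j(p).
\]
Suppose that $\bar M(p',\vec z)$ occurs in $[\bar E(p,\vec z)]-[\bar M(p,\vec z)]$.
By Theorem \ref{thm:general}.a, $\delta(\xi_{p'})>\delta(\xi_p)$ for all choices of
the $b_j$. This means that $p'\succ p$, which proves \eqref{eq:tri}.

For any subset and bijection that satisfy \eqref{eq:tri}, the parameter of an
irreducible module $L$ is the greatest element of
\[
\{p\in\Phi:L\text{ is a composition factor of }\bar E(p,\vec z)\}.
\]
This proves uniqueness. In particular the construction does not depend on
$\vec r$.

(b) The parameters with central character $\chi$ correspond to the irreducible
weight modules of $\bH$ with weights in $\exp^{-1}(\chi)$. Apply Lemma
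\ref{lem:int}.c and Theorem \ref{thm:crit}.

(c) The first claim is Theorem \ref{thm:general}.b. Suppose that
$p\notin\Phi_{\vec z}$. By parts (a) and (b), the central character of $p$ carries
finitely many parameters, and strictly fewer irreducible modules.

(d) Here $\Phi_{\vec z}=\Phi$ by part (c). The bijection of \cite{AMS} has the form
$p\mapsto\bar M(\pi(p),\vec z)$ for a permutation $\pi$ of $\Phi$. It sends $p$ to a
quotient of $\bar E(p,\vec z)$. So $\pi$ preserves central characters, and
$\pi(p)=p$ or $\pi(p)\succ p$. By part (b) the orbits of $\pi$ are finite, so $\pi$
is the identity.

(e) For positive $\vec z$ we have
$\bar E(\zeta p,\vec z)=\zeta\otimes\bar E(p,\vec z)$, by
\cite[Theorem 3.18.e]{AMS}. By Proposition \ref{prop:Laurent}.b this holds in the
Grothendieck group for all $\vec z$. As $m_j(\zeta p)=m_j(p)$, the claim follows from
the uniqueness in part (a).

(f) By part (c), $\Phi_{\vec z}=\Phi$. Put $v=v(p)=\sum_j\log|z_j|\,h_j$. We first
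describe the weights of $\bar E(p,\vec z)$.

By (F3), the weights of $E(p,\vec r)$ with multiplicities are
$w(\sigma_0+\sum_jr_jh_j)$, for a list of elements $w\in W_t$ that does not depend
on $\vec r$. By (F4), each $wv$ lies in the cone spanned by the negative coroots of
$R_t$. With (F1) we get a list $w_1,\ldots,w_N\in W$ such that $w_iv\in\ft_\R^-$, and
such that $\bar E(p,\vec z\,')$ has the weights $w_is(p,\vec z\,')$ for all positive
$\vec z\,'$. By Proposition \ref{prop:Laurent}.b for the elements $\theta_x$, the
latter holds for all $\vec z\,'\in(\C^\times)^d$. So the logarithms of the absolute
values of the weights of $\bar E(p,\vec z)$ are
\begin{equation}\label{eq:wts}
w_i(\sigma_0+v),\qquad i=1,\ldots,N .
\end{equation}
At $\vec z\,'=\vec1$ the algebra is $\cO(T)\rtimes\C[W,\natural]$, so there the set
of weights is $W$-stable. Therefore $w_i\sigma_0$ is dominant for some $i$, say for
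$i=1$.

If $\phi$ is bounded then $\sigma_0=0$. By \eqref{eq:wts}, $\bar E(p,\vec z)$ and
$\bar M(p,\vec z)$ are then tempered.

For general $p$ and $x\in\ft_\R^+$, we use $\sigma_0\perp v$ and
$\langle x,w_iv\rangle\leq0$ to find
\[
\|x-w_i(\sigma_0+v)\|^2\geq\|x-w_i\sigma_0\|^2+\|v\|^2 .
\]
So all the points \eqref{eq:wts} have distance at least $\|v\|$ from $\ft_\R^+$. For
$i=1$ the distance is $\|v\|$, and the nearest point is $w_1\sigma_0$. If
$p'\succ p$ then $\|v(p')\|>\|v\|$, because all $|z_j|>1$. So by \eqref{eq:tri} the
weight with $i=1$ belongs to $\bar M(p,\vec z)$. The point of $\ft_\R^+$ nearest to
an element of $\ft_\R^-+R^\perp$ is its component in $R^\perp$. Hence $\sigma_0=0$ if
$\bar M(p,\vec z)$ is tempered, and $\sigma_0\in R^\perp$ if it is essentially
discrete series.

Suppose that $\sigma_0\in R^\perp$, and let $p'$ have the same central character as
$p$. Then $\sigma_0'+v(p')\in W(\sigma_0+v)$. Comparing the components in $R^\perp$
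gives $\|\sigma_0'\|\geq\|\sigma_0\|$, and so $\|v(p')\|\leq\|v\|$. Thus $p'\succ p$
is impossible, and $\bar E(p,\vec z)$ is irreducible. All this applies to
$|\vec z|=(|z_1|,\ldots,|z_d|)$ as well, with the same points \eqref{eq:wts}. Hence
$\bar M(p,\vec z)$ is essentially discrete series if and only if
$\bar M(p,|\vec z|)$ is. For the latter module the assertion is
\cite[Theorem 3.18.d]{AMS}, by part (d).
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Equal parameters}\

Suppose that all the Coxeter generators for $R_j$ have the same parameter $q$. A
finite Hecke algebra with equal parameters is semisimple unless $q$ is a zero of
its Poincar\'e polynomial \cite{GyUn}. That is, unless $q\neq1$ and $q$ is an
eigenvalue of an element of its Weyl group. Every finite parabolic subgroup embeds
in $W(R_j)$ by taking linear parts. So $B_j$ is given by the equation
$\sum_{w\in W(R_j)}q^{\ell(w)}=0$, and we recover the criterion of \cite{Xi} over
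$\C$.

For inner twists of $\mathrm{GL}_n(F)$, the algebra is a tensor product of affine
Hecke algebras of type $\mathrm{GL}_{e_j}$ with $q=z_j^{2t_{\phi_j}d_j}$, in the
notation of \cite[\S 5.1]{AMS}. Thus $z_j\in B_j$ if and only if the order of $q$
lies in $\{2,\ldots,e_j\}$.

The smallest failure occurs in the Iwahori-spherical component for
$\mathrm{PGL}_2(F)$. Here $T=\C^\times$ and $q=z^2$. At $z=i$ the central character
$\{i,-i\}$ carries three parameters. They are the two unramified twists of the
Steinberg parameter, and one parameter $p$ that is trivial on $\mathrm{SL}_2(\C)$.
There are only two irreducible modules, both of dimension one. They are the
composition factors of $\bar E(p,i)$, and $p\notin\Phi_i$.

\subsection{Classical groups}\

Consider a component of type $B_e$ as in \cite[\S 5.3]{AMS}. The long roots have
$\lambda=t_\tau$, and the short roots have
\[
\lambda=(a_\tau+a'_\tau+2)t_\tau/2,\qquad \lambda^*=|a_\tau-a'_\tau|\,t_\tau/2 .
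\]
The affine Coxeter diagram has type $\widetilde C_e$. Its inner nodes have
parameter $q=z^{2t_\tau}$, and its end nodes have parameters $Q=z^{2\lambda}$ and
$Q^*=z^{2\lambda^*}$. By the semisimplicity criterion in type $B$ \cite{Ari1}, the
excluded values of $z$ are the solutions of
\[
\prod\nolimits_{m=2}^e(1+q+\cdots+q^{m-1})\;
\prod\nolimits_{|m|<e}(Q+q^m)(Q^*+q^m)=0 .
\]
For instance, the example for $\mathrm{Sp}_{58}(F)$ in \cite[\S 5.3]{AMS} has a
component with $e=3$, $Q=q^5$ and $Q^*=q$. For that component, $z$ is excluded
precisely when $q=z^2$ has order $2,3,4,6,8,10,12$ or $14$.

\end{document}
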